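\documentclass{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newenvironment{remark}{\par\noindent{\sc Remark.} }{\par}

\title{Strange attractors in the R\"ossler system: pulses, period incrementing and chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the R\"ossler system $\dot x=-y-z$, $\dot y=x+ay$, $\dot z=b+z(x-c)$ has strange attractors. For every $b>0$ and every sufficiently large $c$, there is a set of values of $a$ of positive Lebesgue measure for which almost every solution starting within distance $c/2$ of the origin has a positive Lyapunov exponent and is distributed according to an SRB measure. Earlier rigorous results produced chaotic invariant sets, but did not show that typical solutions are chaotic. We regard $z$ as a spike generator that resets the amplitude of a linear oscillation, and show that the return map converges, with all its derivatives, to the Ricker map. The limit has a period-incrementing sequence of stable cycles. These persist for the flow, and between any two consecutive ones we find strange attractors, as well as parameters with infinitely many stable periodic orbits. No computer assistance is used.
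\end{abstract}

\begin{keywords}
R\"ossler system, strange attractor, SRB measure, singular limit, Ricker map, period incrementing, homoclinic tangency
\end{keywords}

\begin{AMS}
37D45, 34C28, 37C40, 34E15, 37E05, 37G25
\end{AMS}

\section*{Introduction}

In 1976 R\"ossler~\cite{rossler} proposed a differential equation in three variables, with a single nonlinear term, as a minimal model of chaos. Its solutions spiral outward near a plane, leave the plane in a brief pulse, and fall back closer to the center. The folded band that they trace on a computer screen is called the R\"ossler attractor, and it is one of the standard examples of nonlinear dynamics. This paper addresses the question of whether the equation really has a strange attractor, that is, an attracting set on which typical solutions are chaotic.

For the Lorenz equations the corresponding question was the fourteenth of Smale's problems~\cite{smale}, and Tucker~\cite{tucker} answered it with a computer-assisted proof. That proof relies on the robustness of the Lorenz attractor. A folded band is not expected to be robust, since small changes of the parameters can create stable periodic orbits near the fold. The appropriate goal is then to obtain strange attractors for a set of parameters of positive measure, as was done for unimodal maps by Jakobson~\cite{jakobson} and for strongly dissipative H\'enon maps by Benedicks, Carleson and Young~\cite{BC,BY}.

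The bifurcations of the R\"ossler system have been explored numerically in great detail~\cite{letellier,barrio,malykh}. Among rigorous results, the closest to ours are computer-assisted. Zgliczy\'nski~\cite{zgliczynski} established symbolic dynamics at the classical values $a=b=0.2$, $c=5.7$. Wilczak and Zgliczy\'nski~\cite{WZ} verified two period doublings. Gierzkiewicz and Zgliczy\'nski~\cite{GZ} obtained periodic orbits of all periods, a result later extended to a delayed perturbation~\cite{GS}. By topological methods, Igra~\cite{igra} derived chaotic invariant sets from an assumption on heteroclinic connections. These results leave open the possibility that almost every bounded solution converges to a stable cycle. A generically unfolded homoclinic tangency would give strange attractors by the theorem of Mora and Viana~\cite{MV}, but only small ones, located near the orbit of tangency. To our knowledge, a strange attractor has not been shown to exist in the R\"ossler system for any value of the parameters.

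Our strategy comes from the work of Rubin, Signerska-Rynkowska, Touboul and Vidal~\cite{RSTV} on neuron models with resets. They describe the spikes by a map of one variable and pass to a singular limit in which this map adds a constant until a threshold is reached, and then drops. The limit has stable cycles of periods $2,3,4,\dots$, which persist near the limit. Between consecutive cycles they locate a parameter at which the critical point lands on the fixed point, and they deduce chaos for a positive measure of parameters, conditionally on hypotheses that include a negative Schwarzian derivative and a transversality property.

We apply this scheme with the amplitude of the $(x,y)$ oscillation in place of the adaptation variable and the pulse of $z$ in place of the spike. The main new step is to choose the increment of the same size as the region in which the map turns. The limit is then analytic instead of discontinuous, and it is explicit: it is the Ricker map of population dynamics~\cite{ricker}. All the hypotheses can therefore be checked by hand. Reductions of pulsed flows to explicit maps have a long history in formal asymptotics, for instance in the work of Fowler and McGuinness~\cite{FM} on the Lorenz equations, and chaos in the Ricker family itself is discussed in~\cite{thunberg}. To return from the limit to the flow we use the theory of rank one attractors of Wang and Young~\cite{WY01,WY08,WY13}, which was first applied to slow-fast systems in~\cite{GWY}.

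Section~\ref{sec:setting} introduces the scaling and states the results. In Section~\ref{sec:limit} we prove that the return map converges. Section~\ref{sec:incr} describes the period-incrementing structure of the limit, shows that it persists, and follows solutions from the origin out to the attractor. Section~\ref{sec:chaos} treats the dynamics between the periodic windows.

\section{Setting and main results}\label{sec:setting}

\subsection{The R\"ossler system as an oscillator with pulses}

We study the flow $\Phi_t$ of
\begin{equation}\label{eq:R}
\dot x=-y-z,\qquad \dot y=x+ay,\qquad \dot z=b+z(x-c).
\end{equation}
Throughout, $b>0$ is fixed, and the symbols $O$, $o$ and $\sim$ refer to the limit $c\to\infty$.

If we neglect $a$, and neglect $z$ in the first equation, then $(x,y)=R(\cos t,\sin t)$ is a solution. When $R=c/\cos\theta$, the variable $z$ is damped except for $|t|<\theta$ (modulo $2\pi$), and during that time it is amplified by the factor $\exp(2c(\tan\theta-\theta))$. This produces a pulse near $t=\theta$. We shall work near the radius at which the pulse begins to affect the oscillation. For $c>4\pi b$, define $\Lambda$, $\theta\in(0,\pi/2)$, $R$ and $z_*$ by
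\begin{equation}\label{eq:scales}
\Lambda=\frac12\log\frac{c}{4\pi b},\qquad \tan\theta-\theta=\frac{\Lambda}{c},\qquad R=\frac{c}{\cos\theta},\qquad z_*=\sqrt{\frac{b}{2\theta}},
\end{equation}
and replace $a$ by the parameter $r$ given by
\begin{equation}\label{eq:a}
a=\frac{r}{2\pi\theta R},\qquad\text{where}\quad \frac{1}{2\pi\theta R}\sim\big(12\pi^3c^2\log c\big)^{-1/3}.
\end{equation}
Put $N=c\theta^3$. Then $N\sim3\Lambda\sim\frac32\log c$, so that $\theta=c^{-1/3+o(1)}$, while $e^{\Lambda}=O(\sqrt c)$. For bounded $r$ we obtain the following relations, which will be used constantly:
\begin{equation}\label{eq:orders}
\begin{gathered}
R\sim c,\qquad 2\theta(R-c)\sim3\Lambda,\qquad \Lambda/\theta=o(c),\\
a=O(\theta^2/\Lambda),\qquad ca^2=o(\theta),\qquad \theta^2e^{\Lambda}=o(1).
\end{gathered}
\end{equation}

The half-plane $\Sigma=\{y=0,\ x>0\}$ is transverse to the flow, since $\dot y=x$ there.

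\begin{definition}
We use on $\Sigma$ the coordinates $(v,w)$ given by
\begin{equation}\label{eq:coord}
x=R+\frac{v}{2\theta},\qquad z=z_*\big(e^{v/2}+w\big).
\end{equation}
The return map $\Pi_{c,r}$ is the first return map of~\eqref{eq:R} to $\Sigma$, written in these coordinates.
\end{definition}

Where it is defined, $\Pi_{c,r}$ is an analytic diffeomorphism onto its image. Its limit will be
\begin{equation}\label{eq:limit}
\Pi_{\infty,r}(v,w)=\big(f_r(v)-we^{v/2},\,0\big),\qquad f_r(v)=v+r-e^v.
\end{equation}
In the variable $n=e^v$, the map $f_r$ is the Ricker map $n\mapsto ne^{r-n}$. For $r\ge2$ it has the following elementary properties.
\begin{description}
\item{P1.} $f_r$ is concave, its only critical point is $0$, and $f_r''(0)=-1$. The first two images of $0$ are $v_1=r-1$ and $v_2=2r-1-e^{r-1}$.
\item{P2.} Its Schwarzian derivative $\mathcal Sf=f'''/f'-\frac32(f''/f')^2$ is negative for $v\ne0$, since $\mathcal Sf_r(v)=-e^v(2+e^v)/\big(2(1-e^v)^2\big)$.
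\item{P3.} Its only fixed point is $p=\log r\in(0,v_1)$, and $f_r'(p)=1-r$.
\item{P4.} $f_r(v)\ge v+1$ for $v\le0$.
\end{description}

\subsection{Statement of the results}

An invariant probability measure is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and its conditional measures on unstable manifolds are absolutely continuous. A point is \emph{generic} for a measure if the time average of every continuous function along its forward orbit equals the integral of that function. A \emph{trapping region} is a nonempty compact forward invariant set $\mathcal T$ that some $\Phi_t$, $t>0$, maps into its interior. We use the notion of strange attractor of Wang and Young.

\begin{definition}\label{def:SA}
Let $\mathcal T$ be a trapping region. The set $\bigcap_{t\ge0}\Phi_t(\mathcal T)$ is a \emph{strange attractor} if it carries finitely many ergodic SRB measures such that Lebesgue almost every $\xi\in\mathcal T$ is generic for one of them and satisfies
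\[
\limsup_{t\to\infty}\frac1t\log\|D\Phi_t(\xi)\|>0 .
\]
\end{definition}

\begin{theorem}\label{thm:main}
There are absolute constants $2<s_2<m_2<s_3<m_3<\cdots$ with the following property. Let $b>0$ and $k\ge2$, let $U$ be a neighborhood of $m_k$, and let $U'\subset(m_2,\infty)$ be compact. For every sufficiently large $c$, system~\eqref{eq:R} with $a$ given by~\eqref{eq:a} behaves as follows.
\begin{enumerate}
\item For $r$ in a neighborhood of $s_k$ that does not depend on $c$, it has an attracting periodic orbit that meets $\Sigma$ in exactly $k$ points.
\item For every $r\in U'$ it has a hyperbolic periodic orbit with a transverse homoclinic orbit, and hence a horseshoe.
\item For $r$ in a residual subset of some open interval in $U$, it has infinitely many attracting periodic orbits.
\item For $r$ in a subset of $U$ of positive Lebesgue measure, it has a strange attractor. Moreover, almost every point of the ball $x^2+y^2+z^2\le c^2/4$ has a positive Lyapunov exponent and is generic for one of the SRB measures of this attractor.
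\end{enumerate}
\end{theorem}

Statement 4 is the principal result. Its last sentence says that the attractor is the one that is observed when the equation is started at a random point of moderate size.

\section{The return map in the singular limit}\label{sec:limit}

We need convergence of three derivatives. To obtain it from estimates on values alone, we allow the initial condition and the parameter to be complex. For $L\ge1$ let
\[
\Omega_L=\{(v,w,r)\in\C^3:\ -5\Lambda<\re v<L,\ |\im v|<L,\ |w|<L,\ |r|<L\}.
\]
The large negative values of $\re v$ will serve to follow solutions on their way to the attractor. All estimates in this section are uniform on $\Omega_L$.

\begin{proposition}\label{prop:limit}
Fix $L$. For large $c$, the map $(v,w,r)\mapsto\Pi_{c,r}(v,w)$ is defined at the real points of $\Omega_L$ and extends holomorphically to $\Omega_L$, and
\[
\sup_{\Omega_L}|\Pi_{c,r}(v,w)-\Pi_{\infty,r}(v,w)|\longrightarrow0\qquad(c\to\infty).
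\]
At real points the return time is $2\pi+O(1/c)$, and $\det D\Pi_{c,r}=e^{-2\pi c+O(1)}$.
\end{proposition}

By the Cauchy estimates, all derivatives with respect to $(v,w,r)$ then converge uniformly on compact subsets of $\R^3$.

The proof has three parts. Lemma~\ref{lem:pulse} estimates the pulse when $x(t)$ is given, Lemma~\ref{lem:turn} follows the full system up to time $2\pi$, and a short final step reaches the section. Set
\[
\phi(t)=R\sin t-ct,\qquad \kappa=\sqrt{\frac{2\pi}{c\theta}},\qquad \delta=N^{-1/3},\qquad P=[\theta-\delta\theta,\theta+\delta\theta].
\]
The interval $P$ will contain almost all of the pulse. The choices in~\eqref{eq:scales} were made so that
\begin{equation}\label{eq:ident}
\phi(\theta)=\Lambda,\qquad 2\theta z_*\kappa e^{\Lambda}=1,\qquad b\kappa e^{\Lambda}=z_* .
\end{equation}
We have $\phi'(t)=-2R\sin\frac{t+\theta}{2}\sin\frac{t-\theta}{2}$ and $\phi'(2\pi-t)=\phi'(t)$. On $[0,\pi]$ the first sine is at least $\theta/\pi$, and the second has modulus at least $|t-\theta|/\pi$. Hence $\phi'$ has there the sign of $\theta-t$, and
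\begin{equation}\label{eq:phi}
|\phi'(t)|\ge\frac{2}{\pi^2}c\theta|t-\theta|,\qquad
\phi(t)\le\Lambda-\frac{N}{\pi^2}\Big(\frac t\theta-1\Big)^2\qquad(0\le t\le\pi).
\end{equation}

We call $[0,2\theta]$ and $[2\pi-2\theta,2\pi]$ the \emph{end intervals}, and $[2\theta,2\pi-2\theta]$ the \emph{middle interval}. A continuous function $h:[0,t_*]\to\C$, with $t_*\le2\pi$, is \emph{$K$-admissible} if, where it is defined,
\[
\re h\le\phi'+K/\theta\ \text{ on the end intervals},\qquad \re h\le\phi'/2\ \text{ on the middle interval}.
\]

\begin{lemma}\label{lem:pulse}
Fix $K>0$. Let $h$ be $K$-admissible on $[0,t_*]$ and let $E(t)=\int_0^th$. Then, uniformly in $h$ and $t_*$:
\begin{enumerate}
\item[(i)] $\int_Pe^{\phi(t)}dt=(1+o(1))\kappa e^\Lambda$;
\item[(ii)] $|e^{E(t)}|=O(e^{-c/2})$ for $\pi\le t\le t_*$;
\item[(iii)] $\int_{[0,t_*]\setminus P}(1+t/\theta)\,|e^{E(t)}|\,dt=o(\kappa e^\Lambda)$;
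\item[(iv)] $\int_0^{t_*}\int_0^t|e^{E(t)-E(s)}|\,ds\,dt=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $P$ we have $\phi''=-R\sin t=-(1+o(1))c\theta$, and so $\phi(t)=\Lambda-(1+o(1))c\theta(t-\theta)^2/2$. Since $\delta\theta\sqrt{c\theta}=N^{1/6}\to\infty$, comparison with Gaussian integrals gives (i).

We record three consequences of admissibility. The integral of $\re h$ over any subinterval of an end interval is at most $\Lambda+2K$, because the positive part of $\phi'$ has integral $\Lambda$ there. On the middle interval, \eqref{eq:phi} gives $\re h\le-N/(\pi^2\theta)\le-1/\theta$ for large $c$. On $[\pi/2,\pi]$ we have $\re h\le-c/2$. It follows that
\begin{equation}\label{eq:long}
\re(E(t)-E(s))\le2\Lambda+4K-\pi c/4\qquad\text{if }[s,t]\supset[\pi/2,\pi],
\end{equation}
which proves (ii).

For $t\le\pi$, integration of the two admissibility bounds, together with $\phi\le\Lambda$, yields
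\[
\re E(t)\le2K+\tfrac12\big(\Lambda+\phi(t)\big)\le2K+\Lambda-\frac{N}{2\pi^2}\Big(\frac t\theta-1\Big)^2 .
\]
After the substitution $t=\theta(1+\sigma/\sqrt N)$, the part of the integral in (iii) with $t\le\pi$ is therefore at most
\[
e^{2K+\Lambda}\frac{\theta}{\sqrt N}\int_{|\sigma|>N^{1/6}}(2+|\sigma|)e^{-\sigma^2/(2\pi^2)}d\sigma .
\]
This is $o(\kappa e^\Lambda)$ because $\kappa=\theta\sqrt{2\pi/N}$. The part with $t\ge\pi$ is negligible by (ii).

For (iv) we distinguish three cases. If $s$ and $t$ both lie in the middle interval, the integrand is at most $e^{-(t-s)/\theta}$, and the contribution is $O(\theta)$. If $[s,t]$ meets both end intervals, \eqref{eq:long} applies. Otherwise $[s,t]$ meets exactly one end interval, and the integrand is at most $e^{\Lambda+2K+2-(t-s)/\theta}$. In this case one of $s,t$ lies in that end interval, so the contribution is $O(\theta^2e^\Lambda)$, which tends to zero by~\eqref{eq:orders}.
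\end{proof}

\begin{lemma}\label{lem:turn}
For $(v,w,r)\in\Omega_L$ put $Z=e^{v/2}+w$ and $\bar v=v+r-Ze^{v/2}$. For large $c$, the solution of~\eqref{eq:R} starting at $(R+v/(2\theta),\,0,\,z_*Z)$ exists on $[0,2\pi]$, satisfies $\int_0^{2\pi}|z|\,dt=O(1/\theta)$, and
\[
2\theta\big(x(2\pi)-R\big)=\bar v+o(1),\qquad y(2\pi)=O(1),\qquad z(2\pi)/z_*=e^{\bar v/2}+o(1).
\]
\end{lemma}

\begin{proof}
Let $\omega=\sqrt{1-a^2/4}$, $S(t)=\omega^{-1}e^{at/2}\sin\omega t$ and $C(t)=e^{at/2}\cos\omega t-\frac a2S(t)$. With $h=x-c$ and $E(t)=\int_0^th$, variation of constants gives
\begin{align}
x(t)&=x(0)C(t)-\int_0^tC(t-s)z(s)\,ds,\label{eq:x}\\
y(t)&=x(0)S(t)-\int_0^tS(t-s)z(s)\,ds,\label{eq:y}\\
z(t)&=z_*Ze^{E(t)}+b\int_0^te^{E(t)-E(s)}ds.\label{eq:z}
\end{align}
On $[0,2\pi]$ we have $C(t)=\cos t+\frac a2(t\cos t-\sin t)+O(a^2)$.

\emph{An a priori bound.} Let $M=1+e^L+Le^{L/2}$, so that $|Ze^{v/2}|\le M-1$ on $\Omega_L$. Let $t_*\le2\pi$ be any time such that the solution exists on $[0,t_*]$ and
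\begin{equation}\label{eq:boot}
2\theta\int_0^{t_*}|z|\,dt\le M .
\end{equation}
Write $x(t)=R\cos t+u(t)/(2\theta)$, so that $h=\phi'+u/(2\theta)$. Since $\theta Ra=r/(2\pi)$, $av=o(1)$ and $\theta Ra^2=o(1)$, equation~\eqref{eq:x} becomes
\begin{equation}\label{eq:u}
u(t)=v\cos t+\frac{r}{2\pi}(t\cos t-\sin t)-2\theta\int_0^t\cos(t-s)z(s)\,ds+o(1).
\end{equation}
Thus $u=O(\Lambda)$ on $[0,t_*]$, and $\re u\le2K:=3L+M+1$ wherever $\cos t\ge0$. On the middle interval $-\phi'\ge2N/(\pi^2\theta)\ge2K/\theta$ for large $c$. Where $\cos t\le0$ we have $-\phi'\ge c$, whereas $u/\theta=o(c)$. Hence $h$ is $K$-admissible.

\emph{The pulse.} By~\eqref{eq:z}, \eqref{eq:ident} and Lemma~\ref{lem:pulse}(iii)--(iv),
\begin{equation}\label{eq:conc}
2\theta\int_{[0,t_*]\setminus P}|z|\,dt=o(1).
\end{equation}
Insert this in~\eqref{eq:u} and use $v\theta^2=o(1)$. We get $u=v+o(1)$ for $t\le\theta-\delta\theta$, and $u=v+O(1)$ on $P$. As $P$ has length $o(\theta)$, integration gives
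\[
E(t)=\phi(t)+\frac{vt}{2\theta}+o(1)\qquad(t\in P,\ t\le t_*).
\]
Here $t/\theta=1+O(\delta)$. The function $ve^{\lambda v/2}$ is bounded for $\lambda\in[1/2,2]$, $\re v<L$ and $|\im v|<L$, so $e^{vt/(2\theta)}=e^{v/2}+O(\delta)$. Therefore
\begin{equation}\label{eq:onP}
e^{E(t)}=e^{\phi(t)}\big(e^{v/2}+o(1)\big)\qquad(t\in P,\ t\le t_*).
\end{equation}
Combining \eqref{eq:z}, \eqref{eq:conc}, \eqref{eq:onP}, \eqref{eq:ident} and Lemma~\ref{lem:pulse}(i), (iv), we find for large $c$ that
\[
2\theta\int_0^{t_*}|z|\,dt\le|Ze^{v/2}|+o(1)\le M-\tfrac12 .
\]
This improves~\eqref{eq:boot}. While~\eqref{eq:boot} holds, \eqref{eq:x} and \eqref{eq:y} bound $x$ and $y$, and then \eqref{eq:z} bounds $z$, so the solution cannot blow up. By continuity we may take $t_*=2\pi$. The same computation without absolute values gives
\begin{equation}\label{eq:mass}
2\theta\int_Pz\,dt=Ze^{v/2}+o(1).
\end{equation}

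\emph{The values at time $2\pi$.} If $2\pi-2\theta\le t\le2\pi$ and $s\in P$, then $\cos(t-s)=1+o(1)$. Hence \eqref{eq:u}, \eqref{eq:conc} and \eqref{eq:mass} show that $u(t)=\bar v+o(1)$ for these $t$. This proves the claim on $x(2\pi)$.

The function $\tilde h(t)=h(2\pi-t)$ is also $K$-admissible. If $\tilde E(t)=\int_0^t\tilde h$, then \eqref{eq:z} reads
\[
z(2\pi)=z_*Ze^{E(2\pi)}+b\int_0^{2\pi}e^{\tilde E(t)}dt .
\]
On $P$ we have $\tilde E(t)=\phi(t)+\bar vt/(2\theta)+o(1)$. Since $\bar v=v+O(1)$, the argument for~\eqref{eq:onP} gives $e^{\tilde E}=e^\phi(e^{\bar v/2}+o(1))$ on $P$. Lemma~\ref{lem:pulse}(i)--(iii) and the identity $b\kappa e^\Lambda=z_*$ now prove the claim on $z(2\pi)$.

Finally $S(2\pi)=O(a^2)$, so $x(0)S(2\pi)=o(1)$ and $S(2\pi-s)=O(\theta+s)$. Substitute~\eqref{eq:z} in~\eqref{eq:y}. By Lemma~\ref{lem:pulse} and~\eqref{eq:onP}, the first term of~\eqref{eq:z} contributes $O(\theta z_*\kappa e^\Lambda)=O(1)$ and the second contributes $o(1)$.
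\end{proof}

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:limit}.}
Near $t=2\pi$ we use the time $\tau=R(t-2\pi)$ and the variables $\hat x=2\theta(x-R)$, $y$ and $\hat z=z/z_*$. They satisfy
\begin{gather*}
\frac{d\hat x}{d\tau}=-\frac{2\theta}{R}(y+z_*\hat z),\qquad
\frac{dy}{d\tau}=1+\frac{\hat x}{2\theta R}+\frac{ay}{R},\\
\frac{d\hat z}{d\tau}=\frac{b}{Rz_*}+\hat z\Big(1-\cos\theta+\frac{\hat x}{2\theta R}\Big).
\end{gather*}
For complex $|\hat x|\le6\Lambda$ and bounded $y,\hat z$, this vector field is $(0,1,0)+o(1)$. By Lemma~\ref{lem:turn} we can fix $\tau_0$, independent of $c$, with $|y(2\pi)|\le\tau_0-1$ on $\Omega_L$. The solution extends holomorphically to the disc $|\tau|\le\tau_0$. There $\hat x$ and $\hat z$ vary by $o(1)$, and $y=y(2\pi)+\tau+o(1)$. By Rouch\'e's theorem, $y$ has exactly one zero in the disc, and it is simple. This zero depends holomorphically on $(v,w,r)$, and by uniqueness it is real for real data. It corresponds to a time $T=2\pi+O(1/c)$, at which the coordinates~\eqref{eq:coord} are
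\[
\big(\hat x,\ \hat z-e^{\hat x/2}\big)=(\bar v,0)+o(1)=\Pi_{\infty,r}(v,w)+o(1).
\]

Now let the data be real. By \eqref{eq:x} and \eqref{eq:y}, on $[0,T]$ we have $(x,y)=R(\cos t,\sin t)+o(R)$ and $\dot y=R\cos t+o(R)$. So $y$ is strictly increasing where $\cos t\ge1/2$, and at the other times the solution is not on $\Sigma$. Hence $T$ is the first return time.

The change of coordinates~\eqref{eq:coord} has constant Jacobian, and the component of the vector field normal to $\Sigma$ is $x$. Liouville's formula therefore gives
\[
\det D\Pi_{c,r}=\frac{x(0)}{x(T)}\exp\int_0^T(a+x-c)\,dt .
\]
The first factor tends to $1$, and $(a-c)T=-2\pi c+O(1)$. The first two equations of~\eqref{eq:R}, with $y(0)=y(T)=0$, give
\[
\int_0^Tx\,dt=-a\int_0^Ty\,dt=a\Big(x(T)-x(0)+\int_0^Tz\,dt\Big)=O(a/\theta)=o(1).
\]
This completes the proof. \hfill$\square$

\section{Period incrementing and its persistence for finite $c$}\label{sec:incr}

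\subsection{Critical orbits of the limit map}

For negative $v$, the map $f_r$ adds nearly $r$ at each step, as does the limit map of~\cite{RSTV} below its threshold. As $r$ grows, $v_2$ falls rapidly, and the critical orbit needs more and more steps to come back. Let $g_-$ and $g_+$ be the inverse branches of $f_r$, from $(-\infty,v_1]$ onto $(-\infty,0]$ and $[0,\infty)$ respectively. For $r\ge2$ and $k\ge2$ put
\[
\alpha_k(r)=g_-^{k-2}(0),\qquad \beta_k(r)=g_-^{k-1}(p).
\]
These are smooth functions of $r$. Since $g_-$ is increasing and $g_-(p)<0<p$, we have $0=\alpha_2>\beta_2>\alpha_3>\beta_3>\cdots$. If $v_2=\alpha_k$, the critical point has least period $k$. If $v_2=\beta_k$, then $f_r^{k+1}(0)=p$.

\begin{proposition}\label{prop:ricker}
For each $k\ge2$, the equations $v_2=\alpha_k$ and $v_2=\beta_k$ have unique solutions $r=s_k$ and $r=m_k$ in $[2,\infty)$. They satisfy $2<s_2<m_2<s_3<m_3<\cdots$. We have $v_2<\alpha_k$ for $r>s_k$ and $v_2<\beta_k$ for $r>m_k$, and
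\begin{equation}\label{eq:trans}
\frac{d}{dr}(v_2-\beta_k)<0\qquad\text{at }r=m_k .
\end{equation}
\end{proposition}

\begin{proof}
In this proof a dot denotes $d/dr$. We first show that each of the functions $q=\alpha_k$, $q=\beta_k$ satisfies
\begin{equation}\label{eq:qdot}
\dot q\ge q-1\qquad(r\ge2).
\end{equation}
This is clear for $\alpha_2=0$. The inequality $r-1/r>2\log r$ says that $f_r(-\log r)>p$, so $\beta_2<-\log r$. Differentiating $f_r(\beta_2)=\log r$, we get
\[
\dot\beta_2=-\frac{1-1/r}{1-e^{\beta_2}}>-1>\beta_2-1 .
\]
Suppose now that $q\le0$ satisfies~\eqref{eq:qdot}, and let $\ell=g_-(q)$. From $\ell=q-r+e^\ell$ we get first $\ell<-1$, and then $\ell<-2+e^{-1}<-3/2$. Hence $(2-\ell)e^\ell<\frac72e^{-3/2}<1$, and
\[
(1-e^\ell)\dot\ell=\dot q-1\ge q-2\ge\ell-e^\ell=(\ell-1)(1-e^\ell)+1-(2-\ell)e^\ell>(\ell-1)(1-e^\ell).
\]
So $\ell$ satisfies~\eqref{eq:qdot}, and the claim follows by induction.

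Since $\dot v_2=v_2+3-2r$, the difference $D=v_2-q$ satisfies $\dot D\le D+4-2r$. At $r=2$ we have $D\ge3-e>0$. Thus $\dot D<0$ at every zero of $D$, and there is at most one zero. There is at least one, because $g_-(v)\ge v-r$ implies $q\ge-kr$, so that $D\to-\infty$ as $r\to\infty$. The order of the zeros follows from $\alpha_k>\beta_k>\alpha_{k+1}$.
\end{proof}

\subsection{Trapping region and attracting periodic orbits}

From now on we fix $B>2$ and let $r\in[2,B]$. For Theorem~\ref{thm:main} we choose $B>m_k$ with $U'\subset(2,B)$, and we shrink $U$ to a compact interval in $(2,B)$ with $m_k$ in its interior. Put
\[
A=1+B-e^B,\qquad I=[A,B],\qquad w_0=\tfrac12e^{-B/2},\qquad X=I\times[-w_0,w_0].
\]
We have $A<0$, $f_r(A)\ge A+1$, $f_r(B)\ge A+1$ and $\max f_r\le B-1$. By concavity, $f_r(I)\subset[A+1,B-1]$. Also $|we^{v/2}|\le1/2$ when $v\le B$ and $|w|\le w_0$. Proposition~\ref{prop:limit} therefore shows that, for large $c$, the map $\Pi_{c,r}$ embeds $X$ in its own interior.

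Let $\mathcal T$ be the union of the orbit segments that start in $X$ and end at their first return. It is compact and forward invariant. The forward orbits of the interior points of $X$, taken for $t>0$, form an open subset of $\mathcal T$, and this subset contains $\Phi_7(\mathcal T)$. So $\mathcal T$ is a trapping region.

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:main}, statement 1.}
For $r=s_k$ the point $(0,0)$ has least period $k$ under $\Pi_{\infty,r}$. Its multipliers are $(f_r^k)'(0)=0$ and $0$. By the implicit function theorem, every map that is $C^1$-close to $\Pi_{\infty,s_k}$ on $X$ has an attracting orbit of least period $k$. This includes $\Pi_{c,r}$ for $r$ near $s_k$ and $c$ large. \hfill$\square$

\subsection{Solutions starting near the origin}

\begin{proposition}\label{prop:basin}
For large $c$ and all $r\in[2,B]$, every solution starting in the ball of radius $c/2$ about the origin either reaches $X$ or lies on the one-dimensional stable manifold of a hyperbolic equilibrium.
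\end{proposition}

\begin{proof}
Consider the strip $X'=[-4\Lambda,B]\times[-w_0,w_0]$. By P4 and Proposition~\ref{prop:limit}, a point of $X'$ with $v<A$ is mapped into $X'$, and its coordinate $v$ increases by at least $1/4$. So every point of $X'$ eventually enters $X$, and it is enough to reach $X'$.

Let $z_e\sim b/c$ be the smaller root of $az^2-cz+b=0$. Then $(az_e,-z_e,z_e)$ is an equilibrium. With $c'=c-az_e$, its characteristic polynomial is
\[
\lambda^3+(c'-a)\lambda^2+(1+z_e-ac')\lambda+c'-az_e .
\]
Since $ac\to\infty$, the coefficient of $\lambda$ is negative and the others are positive. By the Routh--Hurwitz criterion one root is negative and two have positive real part.

Define $\zeta=z-z_e$ and
\[
W=\rho e^{i\varphi}=(x-az_e)+\Big(\frac a2+i\omega\Big)(y+z_e),
\]
where $\rho=|W|$ and again $\omega=\sqrt{1-a^2/4}$. System~\eqref{eq:R} becomes
\[
\dot W=\Big(\frac a2+i\omega\Big)W-\zeta,\qquad \dot\zeta=z_e(x-az_e)+\zeta(x-c).
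\]
We have $|x-az_e|\le\rho/\omega$, so $x\le\rho+o(1)$ for $\rho\le c$, because $ca^2\to0$. Put $\rho_1=c-\Lambda/(4\theta)$ and $\rho_2=c-\Lambda/(8\theta)$. As long as $\rho\le\rho_2$ we have $x-c\le-c^{1/3}$, and so, for almost every $t$,
\begin{equation}\label{eq:polar}
\Big|\dot\rho-\frac a2\rho\Big|\le|\zeta|,\qquad \frac{d}{dt}|\zeta|\le\frac{2b}{c}\rho-c^{1/3}|\zeta| .
\end{equation}
Initially $\rho\le(1/2+o(1))c$ and $|\zeta|\le c$. Thus $|\zeta(t)|\le c\exp(-c^{1/3}t)+2bc^{-1/3}$ as long as $\rho\le\rho_2$. It follows that $\rho\le2c/3$ on $[0,1]$, and that $|\zeta|\le1$ for $t\ge1$ as long as $\rho\le\rho_2$.

Suppose that $\rho$ never reaches $\rho_1$. Then the solution is bounded, and~\eqref{eq:polar} gives
\[
\frac{d}{dt}(\rho-|\zeta|)\ge\frac a4(\rho+|\zeta|).
\]
Hence the Lipschitz function $\rho+|\zeta|$ is integrable on $[0,\infty)$ and tends to zero. The solution lies on the stable manifold of the equilibrium.

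Otherwise, let $t_1>1$ be the first time with $\rho=\rho_1$. From then on $\dot\rho=O(1/\theta)$ as long as $\rho\le\rho_2$. So on $[t_1,t_1+8]$ we have $\rho=\rho_1+O(1/\theta)<\rho_2$ and $\dot\varphi=\omega+O(1/\rho)=1+o(1)$. During this time $\varphi$ runs through an interval $[2\pi j-\frac12,2\pi j+\frac12]$, on which $x>0$ and $y$ changes sign. At the resulting intersection with $\Sigma$ we have $x=\rho+o(1)$ and $z=O(1)$. By~\eqref{eq:orders},
\[
v=2\theta(x-R)=-\big(\tfrac72+o(1)\big)\Lambda,\qquad w=z/z_*-e^{v/2}=o(1).
\]
This point belongs to $X'$.
\end{proof}

\section{Chaos between the periodic windows}\label{sec:chaos}

We first establish two more properties of $f_r$. The first leads to homoclinic orbits, and the second is needed for strange attractors.

\subsection{Further properties of the limit map}

\begin{lemma}\label{lem:back}
Let $r>s_2$ and $q\in(v_2,v_1)$. Then $g_+^j(q)\in(0,v_1)$ for all $j\ge1$, and $g_+^j(q)\to p$.
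\end{lemma}

\begin{proof}
We have $v_2<0$, and $g_+$ is a decreasing homeomorphism from $[v_2,v_1]$ onto its subinterval $[0,v_1]$. This gives the first claim, and shows that the orbit of $q$ tends either to $p$ or to a cycle of period two. In the latter case $G=f_r^2$ has a fixed point $u\in[0,p)$, and $u\ne0$ because $G(0)=v_2<0$. On $(0,p]$ we have $G'>0$. By the mean value theorem, $G'>1$ somewhere in $(0,u)$ and $G'=1$ somewhere in $(u,p)$. Since $G'(p)=(r-1)^2>1$, the function $G'$ has a positive local minimum in $(0,p)$. At such a point $\mathcal SG\ge0$. This contradicts P2, because negativity of the Schwarzian derivative is preserved by composition.
\end{proof}

\begin{lemma}\label{lem:repel}
For $r=m_k$, every periodic orbit of $f_r$ in $I$ has a multiplier of modulus greater than one.
\end{lemma}

\begin{proof}
All periodic points lie in $[v_2,v_1]$. This is clear for $p$. In any other cycle all points are at most $v_1$, and the smallest is the image of a larger point, hence of a point of $(p,v_1]$.

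By Singer's theorem~\cite[Theorem II.6.1]{dMvS} and P2, a cycle with multiplier of modulus at most one attracts from at least one side, and its immediate basin contains $0$ or an endpoint of $I$. In the second case the immediate basin contains an interval from a periodic point to $A$ or $B$, and so contains $v_2$ or $v_1$. In both cases the critical orbit converges to the cycle. This is impossible, since the critical orbit lands on $p$ and $|f_r'(p)|>1$.
\end{proof}

\subsection{Horseshoes and homoclinic tangencies}

The next proposition transfers homoclinic orbits of $f_r$ to the return map. The argument is the usual one for perturbations of one-dimensional maps; see~\cite{marotto,PT}.

\begin{proposition}\label{prop:homoclinic}
For large $c$ and $r\in U\cup U'$, the map $\Pi_{c,r}$ has a saddle fixed point near $(p,0)$. For $r\in U'$ this saddle has a transverse homoclinic point. For some $r$ in the interior of $U$ it has a quadratic homoclinic tangency that unfolds with nonzero speed as $r$ varies.
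\end{proposition}

\begin{proof}
The fixed point $(p,0)$ of $\Pi_{\infty,r}$ has multipliers $1-r<-1$ and $0$. Its local unstable manifold lies in $\{w=0\}$, and its local stable manifold is a graph $v=\sigma_\infty(w,r)$ with $\sigma_\infty(0,r)=p$. The local invariant manifolds of a hyperbolic fixed point of a smooth map, invertible or not, depend continuously on the map, together with their derivatives and their derivatives with respect to parameters~\cite{ruelle,PT}. So for large $c$ the continued saddle has local unstable and stable manifolds $w=\gamma_c(v,r)$ and $v=\sigma_c(w,r)$ of uniform size, with $\gamma_c\to0$ and $\sigma_c\to\sigma_\infty$ in $C^2$.

Suppose that $u_0\ne p$ lies in the local unstable manifold at $r=r_0$, and that $f_{r_0}^n(u_0)=p$. For $(u,r)$ near $(u_0,r_0)$ define
\[
\Psi_c(u,r)=v-\sigma_c(w,r),\qquad\text{where }(v,w)=\Pi_{c,r}^n\big(u,\gamma_c(u,r)\big).
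\]
Zeros of $\Psi_c$ correspond to homoclinic points, and $\Psi_c\to\Psi_\infty(u,r)=f_r^n(u)-\log r$ in $C^2$.

If $r_0>m_2$, then $\beta_2\in(v_2,v_1)$. By Lemma~\ref{lem:back} we may take $u_0=g_+^j(\beta_2)$, with $j$ large, and $n=j+1$. The orbit of $u_0$ avoids $0$, so $\partial_u\Psi_\infty\ne0$. This simple zero persists for $r$ near $r_0$ and large $c$. Compactness of $U'$ gives the claim on transverse homoclinic points.

If $r_0=m_k$, take $u_0=g_+^j(0)$, with $j$ large, and $n=j+k+1$. The orbit of $u_0$ visits the nondegenerate critical point exactly once. So at $(u_0,r_0)$ we have $\Psi_\infty=\partial_u\Psi_\infty=0$ and $\partial_u^2\Psi_\infty\ne0$. Using $f_r'(0)=0$ and then~\eqref{eq:trans}, we also find
\[
\partial_r\Psi_\infty=\frac{d}{dr}\Big(f_r^{k-1}(v_2)-f_r^{k-1}(\beta_k)\Big)=(f_r^{k-1})'(\beta_k)\,\frac{d}{dr}(v_2-\beta_k)\ne0 .
\]
Thus $(u_0,r_0)$ is a nondegenerate zero of $(\Psi_\infty,\partial_u\Psi_\infty)$. For large $c$ there is a nearby zero of $(\Psi_c,\partial_u\Psi_c)$, at which $\partial_u^2\Psi_c\ne0$ and $\partial_r\Psi_c\ne0$.
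\end{proof}

\medskip
\noindent\emph{Proof of Theorem~\ref{thm:main}, statements 2 and 3.}
Statement 2 follows from Proposition~\ref{prop:homoclinic} and the Smale--Birkhoff theorem. For statement 3 we use the theorem of Newhouse and Robinson~\cite{newhouse,robinson,PT}. It applies to a smooth one-parameter family of surface diffeomorphisms that unfolds, with nonzero speed, a quadratic homoclinic tangency of a saddle whose determinant has modulus less than one. It asserts that, arbitrarily close to the parameter of tangency, there are open intervals in which a residual set of parameters has infinitely many sinks. Here the determinant is $e^{-2\pi c+O(1)}<1$. \hfill$\square$

\subsection{Strange attractors}

We now state the result of Wang and Young, in the case of one critical point. Its proofs are in~\cite{WY01,WY08,WY13}; the hypotheses are collected in this form in~\cite{WY03,WO}.

\begin{theorem}[Wang--Young]\label{thm:WY}
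Let $I$ and $U$ be compact intervals, let $r_*$ be an interior point of $U$, and let $X=I\times[-w_0,w_0]$. Let $T_{c,r}$ be embeddings of $X$ in its interior, of class $C^3$ in $(v,w,r)\in X\times U$. Assume the following.
\begin{description}
\item{\rm[I]} As $c\to\infty$, $T_{c,r}(v,w)$ converges in $C^3(X\times U)$ to $(F_r(v,w),0)$, where $F_r$ takes values in the interior of $I$.
\item{\rm[II]} The ratios $|\det DT_{c,r}(\xi)|/|\det DT_{c,r}(\xi')|$, for $\xi,\xi'\in X$, are bounded independently of $c$ and $r$.
\item{\rm[III]} The map $f=F_{r_*}(\cdot,0)$ has a single critical point $\hat v$, which is nondegenerate, and $\mathcal Sf<0$ elsewhere. All its periodic orbits have multipliers of modulus greater than one, and $\inf_{n\ge1}|f^n(\hat v)-\hat v|>0$.
\item{\rm[IV]} Let $\hat v(r)$ be the continuation of the critical point, and let $q(r)$ be the point that has under $F_r(\cdot,0)$ the same itinerary as $f(\hat v)$ has under $f$. Then $\frac{d}{dr}\big(F_r(\hat v(r),0)-q(r)\big)\ne0$ at $r_*$.
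\item{\rm[V]} $\partial_wF_{r_*}(\hat v,0)\ne0$.
\end{description}
Then for every sufficiently large $c$ there is a set of $r\in U$ of positive Lebesgue measure for which $T_{c,r}$ has finitely many ergodic SRB measures, and Lebesgue almost every point of $X$ is generic for one of them and has a positive Lyapunov exponent.
\end{theorem}

\noindent\emph{Proof of Theorem~\ref{thm:main}, statement 4.}
Take $T_{c,r}=\Pi_{c,r}$, $F_r(v,w)=f_r(v)-we^{v/2}$ and $r_*=m_k$, with $X$ as in Section~\ref{sec:incr}. Conditions [I] and [II] follow from Proposition~\ref{prop:limit}. Condition [III] follows from P1, P2 and Lemma~\ref{lem:repel}, since the images of $0$ form the finite set $\{v_1,\beta_k,\dots,\beta_2,p\}$, which does not contain $0$. In [IV] we have $\hat v(r)=0$, $F_r(0,0)=g_+(v_2)$ and $q(r)=g_+(\beta_k)$. The derivative in question is therefore $g_+'(\beta_k)\frac{d}{dr}(v_2-\beta_k)$, which is nonzero by~\eqref{eq:trans}. Finally $\partial_wF_r(0,0)=-1$, which is [V].

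Fix $r$ in the set given by Theorem~\ref{thm:WY}, and let $T(\xi)$ denote the return time of $\xi\in X$. To each ergodic SRB measure $\nu$ of $\Pi_{c,r}$ we associate its suspension $\tilde\nu$, defined on continuous functions $\psi$ by
\[
\int\psi\,d\tilde\nu=\Big(\int T\,d\nu\Big)^{-1}\int\!\!\int_0^{T(\xi)}\psi(\Phi_t\xi)\,dt\,d\nu(\xi).
\]
Since $T$ is smooth and positive, $\tilde\nu$ is an ergodic SRB measure of the flow, carried by $\bigcap_{t\ge0}\Phi_t(\mathcal T)$. Both $T$ and the inner integral are continuous on $X$, so a point that is generic for $\nu$ is generic for $\tilde\nu$. If $t_n$ is the time of the $n$th return, then $t_n\le7n$ and $\|D\Pi^n_{c,r}(\xi)\|\le\mathrm{const}\cdot\|D\Phi_{t_n}(\xi)\|$. Hence a positive Lyapunov exponent for the map gives one for the flow.

Both properties are constant along orbits. The exceptional points of $X$ form a set of zero area, so their full orbits form a set of zero volume. All points of $\mathcal T$ reach $X$, and by Proposition~\ref{prop:basin} so do almost all points of the ball of radius $c/2$. This proves statement 4. \hfill$\square$

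\medskip
\begin{remark}
Condition [V] dictates the position of the section. We placed $\Sigma$ in the middle of the phase in which $z$ is amplified, so that a change of $z$ on $\Sigma$ changes the next pulse. On a section in the half-space $x<0$ such a change would be forgotten before the pulse.
\end{remark}

\section{Discussion}

For large $c$, the R\"ossler system behaves like a model with resets. The amplitude of the oscillation grows by a nearly constant amount at each turn, until a pulse sends it back. The size of the pulse depends exponentially on the amplitude, which is why the Ricker map appears. This gives a rigorous form to the familiar description of the R\"ossler attractor by a unimodal map, and it yields strange attractors between any two consecutive windows of the period-incrementing sequence, once $c$ is large enough.

The result has the usual limitations of theorems that start from a singular limit. We give no explicit lower bound for $c$, and the bound depends on $b$ and $k$. The parameter $a$ is small, as specified in~\eqref{eq:a}. In particular we make no claim about the values $a=b=0.2$, $c=5.7$, just as~\cite{BC} makes none about H\'enon's original parameters. Statements 3 and 4 of Theorem~\ref{thm:main} show that parameters with very different behavior lie close together, which is an obstacle to deciding any individual case.

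For larger $a$, simulations show attractors of screw and funnel type, whose return maps have several turning points~\cite{letellier,barrio}. There the pulse acts back on its own growth, and the estimate~\eqref{eq:onP} no longer applies. It would be interesting to find an explicit singular limit in that regime too.

\end{document}
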